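\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\T}{\mathbb{T}^3}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\ee}{\varepsilon}
\newcommand{\Tt}{\vartheta}
\newcommand{\Sv}{\mathbb{S}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\ov}{\overline}

\title[The Navier--Stokes--Fourier system for polyatomic gases]
{The Navier--Stokes--Fourier system for polyatomic gases:
entropy production, momentum regularity and global existence}
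\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Navier--Stokes--Fourier system, adiabatic exponent, entropy
production, compensated integrability, weak solutions}
\subjclass[2020]{35Q30, 35Q79, 35D30, 76N10}

\begin{document}

\begin{abstract}
We construct global weak solutions with large data for a compressible
heat-conducting gas on the three-dimensional torus. The pressure is
$\rho^\gamma+\rho\Tt+\frac a3\Tt^4$, the shear viscosity is of order $1+\Tt$ and
the conductivity is of order $1+\Tt^b$, $b\ge2$. The solutions conserve the total
energy and satisfy the local entropy inequality. The restriction $\gamma>3/2$ of
the existing theory is replaced by $\gamma>\frac98\cdot\frac{3b+2}{3b+1}$. For
the standard value $b=3$ this includes diatomic and polyatomic gases, and every
$\gamma>9/8$ is reached when $b$ is large.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

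\section{Introduction}

The purpose of this paper is to construct global weak solutions, for data of any
size, to the equations of a viscous heat-conducting gas whose adiabatic exponent
$\gamma$ lies below $3/2$. Our range contains $\gamma=7/5$, the exponent of air,
and $\gamma=4/3$.

The large-data theory in three dimensions began with barotropic flows. Lions
\cite{L} treated $\gamma\ge9/5$, and Feireisl, Novotn\'y and Petzeltov\'a
\cite{FNP} reached $\gamma>3/2$. Below that value the energy bounds no longer
prevent the kinetic energy from concentrating. The threshold was passed only
recently. Hong, Peng and Zhu \cite{HPZ} obtained $\gamma>4/3$, and Liu and Zhang
\cite{LZ} obtained $\gamma>9/8$; see also Do and Khai \cite{DK}. These works
develop the compensated integrability of Serre \cite{Se}.

For heat-conducting flows, weak solutions were built by Feireisl \cite{F},
Ducomet and Feireisl \cite{DF}, and Feireisl and Novotn\'y \cite{FN}, whose
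formulation we adopt. Steady flows can be treated for $\gamma$ close to $1$
\cite{MPZ}. To our knowledge, however, every large-data existence theorem for the
evolutionary system in three dimensions with non-degenerate viscosity requires
$\gamma>3/2$.

The barotropic results do not apply to this system, because they use a square
integrable viscous stress. The second law controls $\mu|\nabla u|^2/\Tt$. Thus
$\mu$ has to grow like $\Tt$ in order to give $\nabla u\in L^2$, and the stress is
then known to lie only in some $L^q$ with $q<2$. There is a second obstacle: for
$\gamma<3/2$ the basic bounds do not make the entropy flux $\rho u\log\Tt$
integrable. This paper deals with both.

\subsection{The equations of motion}
Let $\T=\mathbb R^3/\mathbb Z^3$ and $Q_T=(0,T)\times\T$. The density $\rho$, the
velocity $u$ and the absolute temperature $\Tt$ obey
\begin{equation}\label{nsf}
\left\{
\begin{aligned}
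&\partial_t\rho+\Div(\rho u)=0,\\
&\partial_t(\rho u)+\Div(\rho u\otimes u)+\nabla P=\Div\Sv,\\
&\partial_t\eta+\Div(\eta u)-\Div\frac{\kappa(\Tt)\nabla\Tt}{\Tt}
 \ \ge\ \frac{\Sv:\nabla u}{\Tt}+\frac{\kappa(\Tt)|\nabla\Tt|^2}{\Tt^2},\\
&\frac{d}{dt}\int_{\T}\Big(\frac12\rho|u|^2+\mathrm e^{\rm int}\Big)=0 .
\end{aligned}\right.
\end{equation}
Here $P$ is the pressure, while $\eta$ and $\mathrm e^{\rm int}$ are the entropy
and the internal energy per unit volume. For smooth solutions the last line forces
equality in the third. The stress is
\[
\Sv=\Sv(\Tt,\nabla u)=\mu(\Tt)\Big(\nabla u+\nabla u^{\mathsf T}
-\frac23\Div u\,\Id\Big)+\zeta(\Tt)\Div u\,\Id .
\]
The coefficients are smooth on $[0,\infty)$ and satisfy, for some $b\ge2$,
\begin{equation}\label{coef}
\mu\simeq1+\Tt,\qquad|\mu'|\lesssim1,\qquad0\le\zeta\lesssim1+\Tt,\qquad
\kappa\simeq1+\Tt^b .
\end{equation}
We write $\nu=\frac43\mu+\zeta$.

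\subsection{The equation of state}
Given $\gamma>1$ and $a,c_v>0$, we take
\begin{equation}\label{eos}
\begin{gathered}
P=\pi(\rho)+\rho\Tt+\frac a3\Tt^4,\qquad
\mathrm e^{\rm int}=W(\rho)+c_v\rho\Tt+a\Tt^4,\\
\eta=c_v\rho\log\Tt-\rho\log\rho+\frac{4a}3\Tt^3,\\
\pi(\rho)=\rho^\gamma+\delta\rho^3,\qquad
W(\rho)=\frac{\rho^\gamma}{\gamma-1}+\frac\delta2\rho^3 .
\end{gathered}
\end{equation}
The model of interest is $\delta=0$, and $\delta\in(0,1]$ serves only as an
approximation. The terms containing $a$ describe radiation. If $\delta=0$ and
$c_v=1/(\gamma-1)$, the molecular pressure is $\gamma-1$ times the molecular
energy, so $\gamma$ is the adiabatic exponent.

The initial data may contain vacuum. We assume that $\rho_0\ge0$,
$\int\rho_0>0$, $\Tt_0>0$, and
\begin{equation}\label{data}
W(\rho_0),\quad\rho_0|u_0|^2,\quad\rho_0\Tt_0,\quad\Tt_0^4,\quad
\rho_0\log\Tt_0\ \in\ L^1(\T).
\end{equation}

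\subsection{Weak solutions}
Call $g\in C^\infty([0,\infty))$ \emph{admissible} if $g'$ has compact support.

\begin{definition}\label{def}
A weak solution is a triple with $\rho\ge0$ and $\Tt>0$ such that, for every $T$,
the functions $u,\Tt,\log\Tt$ lie in $L^2(0,T;H^1)$, all densities, fluxes and
sources in \eqref{nsf} lie in $L^1(Q_T)$, and the following hold.
\begin{enumerate}
\item The first three lines of \eqref{nsf} hold in distributions on
$[0,\infty)\times\T$, with initial terms $\rho_0$, $\rho_0u_0$ and
$\eta(\rho_0,\Tt_0)$.
\item For every admissible $g$, with initial term $g(\rho_0)$,
\begin{equation}\label{ren}
\partial_tg(\rho)+\Div(g(\rho)u)=(g(\rho)-\rho g'(\rho))\Div u .
\end{equation}
\item For almost every time the total energy equals that of the data.
\end{enumerate}
\end{definition}

Both of our results assume
\begin{equation}\label{gam}
\gamma>\gamma_b:=\frac98\cdot\frac{3b+2}{3b+1}.
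\end{equation}

\subsection{Regularity of the momentum}

\begin{theorem}\label{thm1}
Assume \eqref{coef}--\eqref{data} and \eqref{gam}, and let
$0<\sigma<4(\gamma-\gamma_b)/(4\gamma+1)$. Every weak solution satisfies
\[
\|\rho(1+|u|)\|_{L^2(0,T;H^{-1+\sigma})}\le C .
\]
The constant is independent of $\delta\in[0,1]$. It depends on the data only
through an upper bound for the energy, a positive lower bound for the mass and a
lower bound for the total entropy.
\end{theorem}

\begin{remark}
For barotropic flows, bounds of this type with the exponent $9/8$ are due to Liu
and Zhang \cite{LZ}, as is their use as a compactness criterion. We follow a plan
taken from \cite{LZ} and, in particular, \cite{DK}: average the momentum flux along
a path chosen to regularize the stress, bound the determinant of the average, and
use the continuity equation to reach a mixed moment of density and energy.

What is new is the treatment of a stress outside $L^2$. We average only its cold
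part, and we test with a semi-convex function whose Hessian has small mass. The
hot part is small because the entropy production controls $\nabla\Tt^{b/2}$, which
prevents the temperature from concentrating on that Hessian.
\end{remark}

\subsection{Global existence}

\begin{theorem}\label{thm2}
Assume \eqref{coef}--\eqref{data} and \eqref{gam}, with $\delta=0$. Then
\eqref{nsf} has a weak solution on $(0,\infty)\times\T$.
\end{theorem}

\begin{remark}
For the conductivity $\kappa\simeq1+\Tt^3$ of \cite{FN} the condition is
$\gamma>99/80=1.2375$. Any $\gamma>9/8$ is covered if $b$ is large enough. We do
not reach $9/8$ at a fixed $b$, and we do not claim that $\gamma_b$ is optimal. As
in \cite{FN}, the energy balance is obtained in integrated form.
\end{remark}

Constants may depend on $T$ and on the constitutive laws. Mixed norms such as
$L^2H^1$ are taken on $Q_T$, with time first. The operator $\Delta^{-1}$ removes
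the mean, and $\mathcal R_{ik}=\partial_i\partial_k\Delta^{-1}$.

The paper is arranged as follows. Section \ref{s2} introduces a regularized system
and derives the basic bounds. Section \ref{s3} collects the analytic tools.
Theorem \ref{thm1} is proved in Section \ref{s4} and Theorem \ref{thm2} in Section
\ref{s5}. The regularized system is solved in the Appendix.

\section{The laws of thermodynamics}\label{s2}

\subsection{A regularized system}
We use a regularization that keeps both laws and leaves the continuity equation
unchanged. For $0<\ee\le1$ let $J=e^{\ee^2\Delta}$. We add an unknown velocity $v$
and set
\[
R=J\rho,\qquad j=J(\rho u),\qquad\Theta=J\Tt,\qquad w=Ju-v,
\]
\[
\Sv=\Sv(\Theta,\nabla u),\qquad P=\pi(\rho)+\rho\Theta+\frac a3J\Tt^4,\qquad
\Phi=\Sv:\nabla u+\ee^{-8}(1+\Theta)|w|^2 .
\]
The system, for the unknowns $(\rho,u,v,\Tt)$, is
\begin{subequations}\label{app}
\begin{align}
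&\partial_t\rho+\Div(\rho u)=0,\label{a1}\\
&\partial_t(Rv)+\Div(v\otimes j)=\ee^{-8}(1+\Theta)w,\label{a2}\\
&\Div(\Sv-P\,\Id)=\ee^{-8}J\big((1+\Theta)w\big),\label{a3}\\
&\partial_t(c_vR\Tt+a\Tt^4)+\Div(c_v\Tt j+a\Tt^4Ju)
 -\Div(\kappa(\Tt)\nabla\Tt)\notag\\
&\hspace{4cm}=J\Phi-\Tt J(\rho\Div u)-\frac a3\Tt^4\Div Ju .\label{a4}
\end{align}
\end{subequations}
The divergence of a tensor acts on its second index.

\begin{prop}\label{exist}
Let $\ee,\delta>0$, and let $\rho_0>0$, $u_0$, $\Tt_0>0$ be smooth. Then
\eqref{app} has a global solution with
$(\rho,v,\Tt)|_{t=0}=(\rho_0,u_0,\Tt_0)$. The functions $\rho>0$, $u$ and
$\nabla u$ are continuous, and $v$ and $\Tt>0$ are classical solutions of
\eqref{a2} and \eqref{a4}.
\end{prop}

We postpone the proof to the Appendix. Equations \eqref{a2} and \eqref{a3} give
the balance of linear momentum
\begin{equation}\label{mom}
\partial_tm+\Div\Pi=\Div(\Sv-P\,\Id),\qquad m=J(Rv),\quad\Pi=J(v\otimes j).
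\end{equation}
Test \eqref{a2} with $v$ and \eqref{a3} with $u$. Since $\partial_tR+\Div j=0$,
\[
\frac d{dt}\int\frac12R|v|^2+\int\Phi=\int P\Div u .
\]
Adding $\frac d{dt}\int W(\rho)=-\int\pi(\rho)\Div u$ and the integral of
\eqref{a4}, we obtain the first law:
\begin{equation}\label{first}
\frac d{dt}\int\Big(\frac12R|v|^2+W(\rho)+c_v\rho\Theta+a\Tt^4\Big)=0 .
\end{equation}
Dividing \eqref{a4} by $\Tt$ and using the equation for $\rho\log\rho$, we obtain
the second law:
\begin{equation}\label{second}
\partial_t\eta+\Div F-\Div\frac{\kappa\nabla\Tt}\Tt
=\frac{J\Phi}\Tt+\frac{\kappa|\nabla\Tt|^2}{\Tt^2},
\end{equation}
where
\[
\eta=c_vR\log\Tt-J(\rho\log\rho)+\frac{4a}3\Tt^3,\qquad
F=c_vj\log\Tt-J(u\rho\log\rho)+\frac{4a}3\Tt^3Ju .
\]

From now on a weak solution is regarded as the case $\ee=0$, with $J=\Id$, $v=u$
and $\Phi=\Sv:\nabla u$, and with an inequality in \eqref{second}.

\subsection{Uniform bounds}

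\begin{lemma}\label{bounds}
The following bounds are uniform in $\ee,\delta\in[0,1]$, and depend on the data
as in Theorem \ref{thm1}:
\begin{gather*}
R|v|^2,\ \pi(\rho),\ \rho\Theta,\ \Tt^4\in L^\infty L^1,\qquad
u,\ \Tt,\ \log\Tt,\ \Tt^{b/2}\in L^2H^1,\\
\Tt\in L^{b+8/3}(Q_T),\qquad\Sv\in L^{7/5}(Q_T),\qquad
\|w\|_{L^2(Q_T)}\lesssim\ee^4 .
\end{gather*}
The left-hand side of \eqref{second} is a nonnegative measure of bounded mass.
\end{lemma}

\begin{proof}
The first group of bounds is \eqref{first}. It bounds $\int\eta$ from above. Hence
\eqref{second} bounds the total entropy production, and also
$\int R|\log\Tt|$. By Jensen's inequality $J(1/\Tt)\ge1/\Theta$, so
$\iint\Phi/\Theta\le C$. On the torus,
\[
\int\Big|\nabla u+\nabla u^{\mathsf T}-\frac23\Div u\,\Id\Big|^2
\ge2\int|\nabla u|^2 .
\]
With \eqref{coef}, this gives the $L^2$ bounds on $w$ and on the gradients.

Let $M=\int R$. As $R$ is bounded in $L^\gamma$, the set $\{R\ge M/2\}$ has measure
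bounded from below. On that set $v$ and $\log\Tt$ are bounded in $L^1$.
Poincar\'e's inequality then controls the means of $u$ and $\log\Tt$, and the
$L^4$ bound on $\Tt$ controls that of $\Tt^{b/2}$ in the same way. Finally,
$\int\Tt^{b+8/3}\le\|\Tt^{b/2}\|_6^2\|\Tt^4\|_1^{2/3}$ and $b+8/3\ge14/3$, which
gives the bounds on $\Tt$ and $\Sv$.
\end{proof}

\section{Analytic tools}\label{s3}

\subsection{A semi-convex test function}
We use the theorem of Brenier \cite{B} and McCann \cite{Mc} in the following form.
Let $f>0$ be integrable on a cube $Q$, and let $B$ be the closed ball centered at
the origin with volume $\int_Qf$. There is a convex function $\psi$ on
$\mathbb R^3$ with $\nabla\psi\in B$ and $\det D^2_{\rm ac}\psi=f$ a.e.\ in $Q$.
Here $D^2_{\rm ac}\psi$ is the absolutely continuous part of the Hessian.

\begin{lemma}\label{test}
Let $f>0$ be continuous on $\T$ with $\int f=1$, and let $K$ exceed an absolute
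constant. There are a Lipschitz function $\varphi$ on $\T$, whose Hessian is a
measure, and a symmetric matrix field $H\ge0$ such that
\[
\|\nabla\varphi\|_\infty\le C_0,\qquad|D^2\varphi|(\T)\le C_0K^{-2},\qquad
D^2\varphi+C_0K\,\Id\ge H,\qquad\det H\ge f .
\]
The constant $C_0$ is absolute.
\end{lemma}

\begin{proof}
Let $O$ be the open set where the maximal function of $f$ exceeds $K^3$. Then
$|O|\lesssim K^{-3}$, and $f\le K^3$ outside $O$. Take a Whitney decomposition of
$O$ \cite[Ch.~VI]{St} into cubes $Q_i$ of side $\ell_i$. The cubes $\frac98Q_i$
have bounded overlap, and
\[
\int_{Q_i}f\lesssim K^3\ell_i^3,\qquad\sum_i\ell_i^3\lesssim K^{-3}.
\]
Let $\psi_i$ be the convex function associated with $f$ on $Q_i$, normalized to
vanish at the center. Then $|\nabla\psi_i|\lesssim K\ell_i\lesssim1$. Let
$\chi_i\ge0$ be a cutoff at scale $\ell_i$, equal to $1$ on $Q_i$ and supported in
$\frac98Q_i$. We have
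\[
D^2(\chi_i\psi_i)=\chi_iD^2\psi_i+O(K)\ind_{\frac98Q_i},\qquad
\int\chi_i\Delta\psi_i=-\int\nabla\chi_i\cdot\nabla\psi_i\lesssim K\ell_i^3 .
\]
Take $\varphi=\sum\chi_i\psi_i$ and $H=K\,\Id+\sum\chi_iD^2_{\rm ac}\psi_i$.
\end{proof}

\subsection{Averages along lines}
For $|\xi|\le1$ put
\[
\av h(x)=\int_0^Th(t,x+t\xi)\,dt .
\]
The next lemma is a dual form of velocity averaging \cite{GLPS}.

\begin{lemma}\label{aver}
For each $h\in L^2(Q_T)$ there is $|\xi|\le1$ with
$\|\av h\|_{\dot H^{1/2}}\lesssim\|h\|_{L^2(Q_T)}$.
\end{lemma}

\begin{proof}
The $k$-th Fourier coefficient of $\av h$ is
$\int_0^T\hat h(t,k)e^{2\pi itk\cdot\xi}\,dt$. By Plancherel's theorem in the
variable $k\cdot\xi$, the integral of its squared modulus over $|\xi|\le1$ is at
most $C|k|^{-1}\int_0^T|\hat h(t,k)|^2dt$. Multiply by $|k|$ and sum over $k\ne0$.
\end{proof}

\subsection{Products and commutators}
Let $(f_n)$ be bounded in $L^1(Q_T)$. We call it \emph{time-regular} if
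$\int f_n\chi\,dx$ is precompact in $L^1(0,T)$ for each $\chi\in C^\infty(\T)$. We
call it \emph{space-regular} if
$\sup_n\|f_n(\cdot,\cdot+z)-f_n\|_{L^1}\to0$ as $z\to0$. Both properties are
preserved under approximation in $L^1$, uniformly in $n$. Weak limits are denoted
by a bar. The following is a variant of \cite[Lemma 5.1]{L}.

\begin{lemma}\label{prod}
Let $(f_n)$ be time-regular and $(h_n)$ space-regular. If one sequence is bounded
in $L^\infty$ and the other is equi-integrable, then $\ov{fh}=\bar f\,\bar h$.
\end{lemma}

\begin{proof}
Replacing $h_n$ by a spatial Fej\'er mean of high order changes $f_nh_n$ by a
uniformly small amount in $L^1$. After testing, what remains is a finite sum of
products of a Fourier coefficient of $h_n$ and a moment of $f_n$. The former
converges weakly and the latter in measure, and the hypothesis allows us to pass to
the limit in their product.
\end{proof}

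We also recall two classical facts. The first is the Coifman--Meyer estimate
\cite{CM}. For $3<p<\infty$ and $1/s=1/2+1/p$,
\begin{equation}\label{cm}
\|[f,\mathcal R_{ik}]h\|_{H^{1-3/p}}\lesssim\|[f,\mathcal R_{ik}]h\|_{W^{1,s}}
\lesssim\|f\|_{H^1}\|h\|_p .
\end{equation}
The second follows from the commutator lemma of DiPerna and Lions \cite{DL}. Let
$u\in L^2H^1$, and let $g\in L^\infty$ solve $\partial_tg+\Div(gu)=s\in L^2$. Then
$g$ is a renormalized solution. Moreover, if $\psi\in L^2(Q_T)$ solves
$\partial_t\psi+u\cdot\nabla\psi=\mathcal G\in L^1$, where $u\cdot\nabla\psi$ means
$\Div(\psi u)-\psi\Div u$, then
\begin{equation}\label{dl}
\partial_t(g\psi)+\Div(g\psi u)=g\,\mathcal G+\psi s .
\end{equation}

\section{Regularity of the momentum}\label{s4}

In this section we prove Theorem \ref{thm1}. For small $r>0$ write
$h_r=(1-r^2\Delta)^{-2}h$. The kernel $k_r$ of this operator is the periodization
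of $(8\pi r^3)^{-1}e^{-|x|/r}$. It has integral one, and
\[
0<k_r\lesssim r^{-3},\qquad|\nabla k_r|\le k_r/r .
\]
Set
\begin{equation}\label{K}
e=1+\rho^\gamma+\rho|u|^2,\qquad K=r^{-3/(6b+2)},\qquad\Lambda=K^2 .
\end{equation}
Split the stress into a cold and a hot part,
\[
\Sv^\flat=\Sv\ind_{\{\Tt\le\Lambda\}},\qquad\Sv^\sharp=\Sv\ind_{\{\Tt>\Lambda\}} .
\]
Since $\|\Sv^\flat\|_{L^2}\lesssim\Lambda$, Lemma \ref{aver} provides a velocity
$\xi$ for which
\begin{equation}\label{cold}
\|\av{\Sv^\flat}\|_{\dot H^{1/2}}\lesssim\Lambda .
\end{equation}
All averages in this section use this $\xi$. Define the functions of $x$
\[
\mathfrak e=\av{e_r},\qquad\mathfrak p=\av{1+(\rho_r)^\gamma}.
\]

\subsection{The determinant of the averaged flux}

\begin{prop}\label{det}
For every $\ell>9/(12b+4)$ we have
$\int_{\T}\mathfrak p\,\mathfrak e^{1/2}\lesssim r^{-\ell}$.
\end{prop}

\begin{proof}
Consider the positive symmetric tensor
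\[
A=\av{\rho(u-\xi)\otimes(u-\xi)+(1+P)\Id}.
\]
By Lemma \ref{bounds}, $\int\tr A\lesssim1$. Jensen's inequality gives
$A_r\ge\mathfrak p\,\Id$, and clearly $\tr A_r\gtrsim\mathfrak e$. Hence
$\det A_r\gtrsim\mathfrak p^2\mathfrak e$, and it suffices to bound
\[
D=\int(\det A_r)^{1/2}.
\]

Apply Lemma \ref{test} to $f=(\det A_r)^{1/2}/D$. The function $\varphi_r$ is of
class $C^3$. Test the momentum equation with $\nabla\varphi_r(x-t\xi)$ and the
continuity equation with $\xi\cdot\nabla\varphi_r(x-t\xi)$, and subtract. The terms
at the ends of the time interval are bounded, since $\rho(u-\xi)\in L^\infty L^1$.
As $\int\Delta\varphi_r=0$, we get
\[
\int A:D^2\varphi_r\le C+\int\av\Sv:D^2\varphi_r .
\]
The arithmetic--geometric mean inequality gives $A_r:H\ge3(f\det A_r)^{1/3}$.
Therefore
\begin{equation}\label{D}
3D^{2/3}\le\int A_r:(D^2\varphi+C_0K\,\Id)
\le CK+\int\av{\Sv^\flat}:D^2\varphi_r+\int\av{\Sv^\sharp}:D^2\varphi_r .
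\end{equation}

\emph{The cold part.} The Littlewood--Paley block of $D^2\varphi$ at frequency
$2^q$ is $O(K^{-2})$ in $L^1$ and $O(2^q)$ in $L^\infty$. Its squared $L^2$ norm is
thus $O(2^qK^{-2})$, and
\[
\|D^2\varphi_r\|_{\dot H^{-1/2}}^2\lesssim K^{-2}\sum_{q\ge0}(1+4^qr^2)^{-4}
\lesssim K^{-2}|\log r| .
\]
By \eqref{cold}, the first integral on the right of \eqref{D} is at most
$CK|\log r|^{1/2}$.

\emph{The hot part.} Put $h(t,x)=\Delta\varphi_r(x-t\xi)+4C_0K$. Since
$D^2\varphi_r\ge-C_0K\,\Id$ and $K\le1/r$,
\[
|D^2\varphi_r(x-t\xi)|\lesssim h\lesssim1/r .
\]
Let $Z=(\Tt-\Lambda/2)_+^2$, so that $|\Sv^\sharp|\lesssim Z^{1/2}|\nabla u|$. By
the Cauchy--Schwarz inequality,
\[
\Big|\int\av{\Sv^\sharp}:D^2\varphi_r\Big|
\lesssim r^{-1/2}\Big(\iint Zh\Big)^{1/2}.
\]
We now move one derivative from $\varphi_r$ to the temperature:
\[
\iint Zh\lesssim\iint|\nabla Z|+K\iint Z .
\]
We have
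$|\nabla Z|\lesssim\Tt^{2-b/2}\ind_{\{\Tt>\Lambda/2\}}|\nabla\Tt^{b/2}|$. The bounds
$\nabla\Tt^{b/2}\in L^2$ and $\Tt\in L^{b+8/3}$ give
\[
\iint|\nabla Z|\lesssim\Lambda^{2/3-b},\qquad\iint Z\lesssim\Lambda^{-2/3-b}.
\]
So the second integral in \eqref{D} is at most $Cr^{-1/2}\Lambda^{1/3-b/2}$, which
equals $CK$ by \eqref{K}.

Altogether $D\lesssim K^{3/2}|\log r|^{3/4}$, and $K^{3/2}=r^{-9/(12b+4)}$.
\end{proof}

\subsection{The conservation of mass}

\begin{proof}[Proof of Theorem \ref{thm1}]
Fix $x$ and let $y(t)=\rho_r(t,x+t\xi)$. The continuity equation gives
\[
|y'|\le r^{-1}(\rho|u-\xi|)_r\lesssim r^{-1}(y\,e_r)^{1/2}.
\]
Thus the oscillation of $y^{(\gamma+1)/2}$ on $(0,T)$ is at most
$Cr^{-1}(\mathfrak p\mathfrak e)^{1/2}$. Also
$\inf y^{\gamma+1}\lesssim\mathfrak p\mathfrak e$. Hence
$\sup y^{\gamma+1}\lesssim r^{-2}\mathfrak p\mathfrak e$.

Let $I=\av{\rho_re_r}$. The ratio $I/\mathfrak e$ is the mean of $y$ with weight
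$e_r$, and $e_r\lesssim r^{-3}$. We therefore have two bounds,
\[
(I/\mathfrak e)^{\gamma+1}\lesssim r^{-2}\mathfrak p\mathfrak e,\qquad
(I/\mathfrak e)^\gamma\le\av{(\rho_r)^\gamma e_r}/\mathfrak e
\lesssim r^{-3}\mathfrak p/\mathfrak e .
\]
Multiply the first by the cube of the second. With $\lambda=4/(4\gamma+1)<1$, this
yields
\[
I\lesssim r^{-11/(4\gamma+1)}\,\mathfrak e^{1-\lambda}
(\mathfrak p\,\mathfrak e^{1/2})^\lambda .
\]
Let $N=\rho(1+|u|)$, so that $(N_r)^2\lesssim\rho_re_r$. H\"older's inequality and
Proposition \ref{det} give
\[
\|N_r\|_{L^2(Q_T)}^2\lesssim\int I\,dx\lesssim r^{-(11+4\ell)/(4\gamma+1)} .
\]
As $\ell$ decreases to $9/(12b+4)$, the exponent $(11+4\ell)/(4\gamma+1)$ tends to
\[
2-\frac{8(\gamma-\gamma_b)}{4\gamma+1}<2-2\sigma .
\]
Thus $\sum r^{2-2\sigma}\|N_r\|_{L^2}^2$, taken over small dyadic $r$, is bounded.
By Plancherel's theorem this sum controls $\|N\|^2_{L^2H^{-1+\sigma}}$.
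\end{proof}

\section{Global existence}\label{s5}

\subsection{Outline of the proof}
We first let $\ee\to0$ and then $\delta\to0$. One statement covers both limits.

\begin{prop}\label{core}
Assume \eqref{gam}, and consider a sequence of one of the following kinds.
\begin{enumerate}
\item[(A)] Solutions of \eqref{app} with $\ee_n\to0$, a fixed $\delta>0$, and fixed
smooth data with $\rho_0,\Tt_0>0$.
\item[(B)] Weak solutions with $\delta_n\to\delta=0$, whose initial densities of
mass, momentum, energy and entropy converge in $L^1$ to those of data satisfying
\eqref{data}.
\end{enumerate}
Then a subsequence converges to a weak solution with parameter $\delta$ and with the
limiting data.
\end{prop}

Theorem \ref{thm2} follows. Indeed, by truncation and mollification we can choose
smooth $u_0^n$ and $\Tt_0^n>0$ such that
\[
u_0^n\to u_0\ \text{in }L^2(\rho_0dx),\qquad\Tt_0^n\to\Tt_0\ \text{in }L^4,\qquad
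(\Tt_0^n,\log\Tt_0^n)\to(\Tt_0,\log\Tt_0)\ \text{in }L^1(\rho_0dx).
\]
Next choose smooth $\rho_0^n>0$ converging fast enough to $\rho_0$ in $L^\gamma$,
and then $\delta_n\to0$ with $\delta_n\int(\rho_0^n)^3\to0$. Proposition
\ref{exist} and case (A) give weak solutions with these data, and case (B) applies
to them.

The rest of the section proves Proposition \ref{core}. We fix $T$, pass freely to
subsequences and often omit the index $n$. A diagonal argument covers all times. Let
$\rho$ and $u$ be the weak limits of $\rho_n$ and $u_n$.

\subsection{The balance of linear momentum}
We claim that in both cases, for some $\sigma\in(0,1)$,
\begin{gather}
N_n:=R(1+|v|)\ \text{ is bounded in }L^2H^{-1+\sigma}\cap L^\infty L^1,\label{h1}\\
j-Rv\to0\ \text{ in }L^2L^{12/7},\qquad
\Xi:=\Pi-m\otimes u\to0\ \text{ in }L^1L^{4/3}.\label{h2}
\end{gather}
In case (B), \eqref{h1} is Theorem \ref{thm1} and both differences vanish.

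In case (A), $\rho$ is bounded in $L^\infty L^3$. Hence $N_n$ is bounded in
$L^\infty L^{3/2}$, which gives \eqref{h1}, and $j$ is bounded in $L^2(Q_T)$. From
$\|u(\cdot+z)-u\|_4\lesssim|z|^{1/4}\|u\|_{H^1}$ we get
\[
\|J(hu)-uJh\|_q\lesssim\ee^{1/4}\|h\|_p\|u\|_{H^1},\qquad1/q=1/p+1/4 .
\]
Moreover $\|R\|_{L^\infty}+\|j\|_{L^2L^\infty}\lesssim\ee^{-3}$, while
$\|w\|_{L^2}\lesssim\ee^4$. Up to errors tending to zero in $L^2L^{12/7}$, we
therefore have $j=Ru=Rv$ and $m=Jj=(JR)u$. Up to errors tending to zero in
$L^1L^{4/3}$, we then have $\Pi=J(u\otimes j)=u\otimes Jj=m\otimes u$. This proves
\eqref{h2}.

\emph{The convective term.} By \eqref{ren}, $g(\rho_n)$ is time-regular for
admissible $g$, so Lemma \ref{prod} gives $\ov{g(\rho)u}=\ov{g(\rho)}\,u$. We also
have
\begin{equation}\label{tail1}
\lim_{k\to\infty}\sup_n\iint_{\{\rho_n>k\}}\rho_n\log\rho_n\,(1+|u_n|)=0 .
\end{equation}
This follows from $\rho\in L^\infty L^3$ in case (A), and from
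$\rho\in L^\infty L^\gamma$ and $\sqrt\rho\,u\in L^2$ in case (B). Thus
$\rho_nu_n$, $j_n$ and $m_n$ all converge weakly in $L^1$ to $m=\rho u$. Since
$|m_n|^2/JR\le J(R|v|^2)$, convexity gives $\rho|u|^2\in L^\infty L^1$.

Bessel kernels are positive, so \eqref{h1} bounds $m_n$ in $L^2H^{-1+\sigma}$. By
\eqref{mom}, $\partial_tm_n$ is bounded in $L^1H^{-3}$. After decreasing $\sigma$,
the Aubin--Lions--Simon lemma \cite{Si} gives
\begin{equation}\label{ms}
m_n\to m\quad\text{in }L^2H^{-1+\sigma}.
\end{equation}
For smooth $\chi$, the $H^{-1}$--$H^1$ pairing of $m_i$ with $\chi u_k$ equals
$\int\chi m_iu_k$, both along the sequence and in the limit. As in \cite{LZ}, this
follows by truncating $u$, because $|m||u|$ is integrable. Hence
$\Pi_n\to\rho u\otimes u$ in distributions, up to $t=0$.

\emph{The effective flux.} For $\mu,u\in H^1$ one has the identity
\begin{equation}\label{id}
\Div\Sv=\nabla(\nu\Div u)-\curl(\mu\curl u)+2Y,\qquad
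Y_i=\partial_k\mu\,\partial_iu_k-\partial_i\mu\Div u .
\end{equation}
Put $G=\nu(\Theta)\Div u-P$ and $\psi=\Delta^{-1}\Div m$. Applying
$\Delta^{-1}\Div$ to \eqref{mom} gives
\begin{equation}\label{psi}
\partial_t\psi+u\cdot\nabla\psi=\mathcal G:=G-\int_{\T}G+2\Delta^{-1}\Div Y
-\mathcal C(m,u)-\mathcal R_{ik}\Xi_{ik}.
\end{equation}
Here $\mathcal C(m,u)$ is the distribution that pairs a test function $h$ to the
duality product of $m_i$ and $[u_k,\mathcal R_{ik}]h$. By \eqref{cm} with
$p=3/\sigma$,
\begin{equation}\label{C}
\|\mathcal C(m,u)\|_{p'}\lesssim\|m\|_{H^{-1+\sigma}}\|u\|_{H^1}.
\end{equation}

For a fixed smooth $\tilde m$, the sequence $\mathcal C(\tilde m,u_n)$ is bounded in
$L^2H^1$. Hence \eqref{ms} and \eqref{C} show that $\mathcal C(m_n,u_n)$ is
space-regular and equi-integrable. The same holds for $\Delta^{-1}\Div Y_n$. Indeed,
$Y_n$ is bounded in $L^1$ and $\Delta^{-1}\Div$ has an integrable kernel, while
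\eqref{id} gives a bound in $L^{7/5}$.

\emph{The pressure.} Fix a small $\beta>0$. Take admissible functions $g\ge1$ that
increase to $(1+z)^\beta$ and satisfy $|zg'|\le g$. Then $g(\rho)$ is bounded in
$L^\infty L^{\gamma/\beta}$. Integrating \eqref{dl} gives, for almost all $t_1<t_2$,
\[
\int_{t_1}^{t_2}\!\!\int g(\rho)\,\mathcal G
=\Big[\int g(\rho)\psi\Big]_{t_1}^{t_2}
-\int_{t_1}^{t_2}\!\!\int\psi\,(g-\rho g')\Div u .
\]
The function $\psi$ is bounded in $L^\infty L^{5/4}$, and in $L^2L^q$ for some
$q>2$. So the right-hand side is bounded if $\beta$ is small. Furthermore,
$\mathcal G+P$ is bounded in $L^1L^q$ for some $q>1$. We conclude that
\begin{equation}\label{press}
\iint_{Q_T}P_n(1+\rho_n)^\beta\le C .
\end{equation}
Since $\Tt_n$ is bounded in $L^{14/3}$, it follows that $P_n$ is equi-integrable. In
case (B) it also follows that $\delta_n\rho_n^3\to0$ in $L^1$.

By \eqref{ms}, $\psi_n\to\psi$ in $L^2(Q_T)$. We may therefore pass to the limit in
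\eqref{ren}, \eqref{psi} and \eqref{dl}. Applying \eqref{dl} also to the two
limiting equations and comparing, we find
$\ov{g(\rho)\mathcal G}=\ov{g(\rho)}\;\ov{\mathcal G}$. The last term of
\eqref{psi} tends to zero, and Lemma \ref{prod} applies to the three terms before
it. Hence
\begin{equation}\label{flux}
\ov{g(\rho)G}=\ov{g(\rho)}\;\ov G\qquad\text{for every admissible }g .
\end{equation}

\subsection{The temperature}
Interpolating in \eqref{h1} bounds $N_n$ in $L^qH^{-s}$ for some $q>2$ and $s<1$.
The functions $(|\log\Tt_n|-k)_+$ are bounded in $L^2H^1$, and they tend to zero in
$L^1(Q_T)$ as $k\to\infty$, uniformly in $n$. By interpolation they tend to zero
uniformly in $L^{q'}H^s$. Therefore
\begin{equation}\label{tail2}
\lim_{k\to\infty}\sup_n\iint N_n\,(|\log\Tt_n|-k)_+=0 .
\end{equation}
By \eqref{h2}, \eqref{tail1} and \eqref{tail2}, the entropy $\eta_n$ and its flux
$F_n$ are equi-integrable. Here the radiative flux $\Tt^3Ju$ is bounded in
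$L^2L^{12/11}$. Also $\kappa\nabla\Tt/\Tt$ is bounded in some $L^q(Q_T)$ with
$q>1$, because $\sqrt\kappa\,\nabla\Tt/\Tt\in L^2$ and $\Tt\in L^{b+8/3}$. Hence
\eqref{second} shows that $\eta_n$ is time-regular. So are $R_n$ and
$J(\rho_n\log\rho_n)$, by approximation with admissible functions.

We now use the monotonicity argument of \cite{FN}. Bounded Lipschitz functions of
$\log\Tt_n$ are space-regular, and $\tau=\Tt/(1+\Tt)$ is one of them. Apply Lemma
\ref{prod} to $\eta_n$, $R_n$ and $J(\rho_n\log\rho_n)$, using \eqref{tail2} to
truncate the logarithm. This gives
\[
0=\ov{\eta\tau}-\bar\eta\,\bar\tau
=c_v\rho\,\Cov(\log\Tt,\tau)+\frac{4a}3\Cov(\Tt^3,\tau),
\]
where the covariances refer to the Young measure of $\Tt_n$. Both are nonnegative,
and the second vanishes only for a Dirac mass. Thus $\Tt_n$ and $\Theta_n$ converge
in $L^4(Q_T)$ to a function $\Tt$. It is positive a.e., since $\log\Tt_n$ is bounded
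in $L^2$.

\subsection{The density}
At almost every point, let $X$ and $X'$ be independent random variables distributed
according to the Young measure of $\rho_n$. Let $T_k$ be smooth, concave and
nondecreasing, with $T_k(z)=z$ for $z\le k$ and $T_k(z)=2k$ for $z\ge3k$. Write
$\ov T_k=\mathbb E\,T_k(X)$ and $V_k=\Var T_k(X)$. Since the temperature converges
strongly, \eqref{flux} reads
\begin{equation}\label{cov}
\nu(\Tt)\,\Gamma_k=\Cov\big(\pi(X)+\Tt X,\,T_k(X)\big)\ge0,\qquad
\Gamma_k:=\ov{T_k(\rho)\Div u}-\ov T_k\Div u .
\end{equation}
With $d=|T_k(X)-T_k(X')|$, the covariance is at least
\[
\tfrac12\mathbb E\,[d^{\gamma+1}+\Tt d^2]\ge(1+\Tt)\big(V_k-\tfrac12\big).
\]
The thermal pressure thus compensates for the growth of $\nu$, and
$V_k\lesssim1+\Gamma_k$. On the other hand,
\[
\iint\Gamma_k=\lim_n\iint(T_k(\rho_n)-\ov T_k)\Div u_n
\lesssim\Big(\iint V_k\Big)^{1/2}.
\]
So $\iint V_k\le C$, and Fatou's lemma gives
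\begin{equation}\label{var}
V_k\le V:=\Var X\in L^1(Q_T).
\end{equation}
From here we follow \cite{FNP}, using the variance as in \cite{LZ}.

We first show that $\rho$ satisfies \eqref{ren}. We have
\[
\partial_t\ov T_k+\Div(\ov T_ku)=s_k:=\ov{(T_k(\rho)-\rho T_k'(\rho))\Div u},
\]
with initial value $T_k(\rho_0)$. Renormalize this equation by an admissible $g$,
with $g'$ supported in $[0,L]$. The additional term satisfies
\[
\iint|g'(\ov T_k)s_k|\lesssim
\Big(\iint_{\{\ov T_k\le L\}}k^2\,\mathbb P(X\ge k)\Big)^{1/2}.
\]
For $k\ge2L$ the last integrand is at most $4V$, by Chebyshev's inequality. It tends
to zero a.e., because $\mathbb EX^2<\infty$. Letting $k\to\infty$ gives \eqref{ren}.

Next let $L_k(z)=z\int_1^zT_k(s)s^{-2}ds$, so that $zL_k'-L_k=T_k$. Up to a linear
function, $L_k(\cdot+h)$ is admissible for $h>0$. Letting $h\to0$, we may use $L_k$
in \eqref{ren}, both for $\rho_n$ and for $\rho$. Since $\Gamma_k\ge0$, for a.e.\ $t$,
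\[
\int\big(\mathbb EL_k(X)-L_k(\rho)\big)(t)
\le\int_0^t\!\!\int\big(T_k(\rho)-\ov T_k\big)\Div u .
\]
We have $|T_k(\rho)-\ov T_k|\le V^{1/2}$, so the right-hand side tends to zero by
\eqref{var} and dominated convergence. Hence $\mathbb E[X\log X]=\rho\log\rho$ a.e.
By strict convexity $X=\rho$, that is, $\rho_n\to\rho$ in $L^1(Q_T)$.

\subsection{Passage to the limit}
The density and the temperature converge in measure. By \eqref{press}, the pressure
and the internal energy converge in $L^1(Q_T)$. The viscosities converge in $L^2$, so
$\Sv_n\rightharpoonup\Sv(\Tt,\nabla u)$. This gives the momentum equation.

For the kinetic energy, $\int R|v|^2=\int m\cdot u-\int Rv\cdot w$. The last term
tends to zero in $L^2(0,T)$, and the first converges to $\int\rho|u|^2$ in
distributions. Hence \eqref{first} yields the conservation of energy.

By \eqref{h2}, \eqref{tail1} and \eqref{tail2}, the sequences $\eta_n$ and $F_n$
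converge weakly in $L^1$ to $\eta(\rho,\Tt)$ and $\eta(\rho,\Tt)u$. The conductive
flux is the gradient of $\int_1^{\Tt_n}\kappa(z)z^{-1}dz$, which converges in $L^1$.
Finally, for a test function $\chi\ge0$ and $h>0$,
\[
\iint\chi\,\frac{J\Phi_n}{\Tt_n}\ge
\iint J\Big(\frac\chi{\Tt_n+h}\Big)\,\Sv(\Theta_n,\nabla u_n):\nabla u_n .
\]
This term and the conductive production are nonnegative quadratic forms in weakly
convergent gradients, with coefficients converging in measure. They are therefore
lower semicontinuous. Letting $h\to0$ gives the entropy inequality. The initial
terms converge by assumption. This proves Proposition \ref{core}, and with it
Theorem \ref{thm2}. \qed

\section{Appendix}

We prove Proposition \ref{exist}. Constants may now depend on $\ee$ and $\delta$.

\subsection{Local existence}
Let $\rho_0>0$ belong to $C^\alpha$ for some $\alpha\in(0,1)$, and let $v_0$ and
$\Tt_0>0$ be smooth. Let $\mathcal K$ be the set of triples
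$(\tilde\rho,\tilde v,\tilde\Tt)$ on $[0,t_*]\times\T$, $t_*\le1$, that satisfy
\[
\tilde\rho\ge\tfrac12\min\rho_0,\quad
\|\tilde\rho(t)\|_{C^\alpha}\le2\|\rho_0\|_{C^\alpha},\quad
|\tilde v|\le\|v_0\|_\infty+1,\quad0\le\tilde\Tt\le\|\Tt_0\|_\infty+1,
\]
and whose space-time $C^{\alpha'}$ norm is at most $L$. This set is convex and
compact in the uniform topology.

For such a triple, \eqref{a3} is a linear coercive problem for $u(t)$. It is
strongly elliptic, with coefficients that are smooth in $x$. By the Lax--Milgram
lemma and the Schauder estimates, $u$ is bounded in $L^\infty C^{1,\alpha}$,
independently of $\alpha'$ and $L$. By interpolation it is H\"older continuous in
time with values in $C^1$.

Solve \eqref{a1} by characteristics, and define $R$ and $j$ from its solution $\rho$.
Then solve \eqref{a2} by characteristics and \eqref{a4} for $\Tt$, with $\Theta$ and
$\Phi$ computed from the given triple. Equation \eqref{a4} reads
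\begin{multline}\label{heat}
(c_vR+4a\Tt^3)\partial_t\Tt+(c_vj+4a\Tt^3Ju)\cdot\nabla\Tt
-\Div(\kappa(\Tt)\nabla\Tt)\\
=J\Phi-\Tt J(\rho\Div u)-\frac{4a}3\Tt^4\Div Ju .
\end{multline}
Its given coefficients are smooth in $x$ and H\"older continuous in $t$. Moreover
$J\Phi\ge0$, and $R\ge c>0$ because the heat kernel is positive. The maximum
principle bounds $\Tt$ from above and away from zero. The equation is thus uniformly
parabolic, and it has a unique classical solution, smooth in $x$, whose H\"older norm
is controlled by the data and the spatial bounds on the coefficients
\cite[Ch.~V]{LSU}.

The new triple therefore has a space-time H\"older bound that does not depend on
$\alpha'$ or $L$. We fix these two parameters accordingly. The other four conditions
hold if $t_*$ is small in terms of
\begin{equation}\label{crit}
\alpha,\quad\min\rho_0,\quad\|\rho_0\|_{C^\alpha},\quad\|v_0\|_\infty,\quad
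\|\Tt_0\|_\infty .
\end{equation}
The resulting map of $\mathcal K$ into itself is continuous, by compactness and the
uniqueness in each step. Schauder's theorem gives a local solution.

\subsection{Continuation}
It remains to control the quantities \eqref{crit} on any bounded interval of
existence. By \eqref{first}, $v$ is bounded in $L^\infty L^2$ and $P$ in
$L^\infty L^1$, while $\Theta$ and $J\Tt^4$ are bounded together with all their
spatial derivatives. Elliptic regularity for \eqref{a3} gives
$\|u\|_{W^{1,6}}\lesssim1+\|P\|_6$. By \eqref{id},
\[
\nabla G-\curl(\mu\curl u)=\ee^{-8}J((1+\Theta)w)-2Y,\qquad
\Div(\mu\curl u)=\nabla\mu\cdot\curl u .
\]
Consequently
\begin{equation}\label{G}
\|G\|_{W^{1,6}}+\|\mu\curl u\|_{W^{1,6}}\lesssim1+\|P\|_6
\lesssim1+\|\pi(\rho)\|_\infty^{5/6}.
\end{equation}
Along the trajectories of $u$,
\begin{equation}\label{ode}
\frac d{dt}\log\rho=-\frac{G+P}{\nu(\Theta)} .
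\end{equation}
Suppose that $\max\rho$ reaches a large level for the first time. At a maximum point,
\eqref{G} and $P\ge\pi(\rho)$ make the right-hand side of \eqref{ode} negative, which
is impossible. Hence $\rho$ is bounded.

It follows that $G$ is bounded in $C^{1/2}$, that $\Div u$ and $\curl u$ are bounded,
and that $\rho$ stays away from zero. The velocity is then log-Lipschitz, so its flow
and the inverse flow are uniformly H\"older continuous. The right-hand side of
\eqref{ode} is Lipschitz in $\rho$ and H\"older in $x$. Gronwall's lemma now bounds
$\rho$ in $L^\infty C^\alpha$ for some $\alpha>0$. Finally, the maximum principle in
\eqref{a2} and \eqref{heat} bounds $v$ and $\Tt$. The local construction can thus be
restarted with a uniform time step, and the solution is global. \qed

\end{document}
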